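\documentclass[authoryear]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,natbib}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\res}{\mathrm{res}}
\newcommand{\hres}{\widehat{\mathrm{res}}}
\newcommand{\Wr}{\mathrm{Wr}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}
\begin{frontmatter}
\title{Learning mixtures of polynomial Markov random fields from logarithmically many observations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent Integration by parts is used to derive estimating equations for mixtures of $k$ densities on $\R^d$ whose logarithms are polynomials of degree $m$. The equations are linear in the coefficients of a differential operator and contain neither weights nor normalizing constants. When the components are Markov random fields of degree $D$, this leads to a polynomial-time estimator of the potentials and weights whose sample size is proportional to $\log d$ and polynomial in $D$. All exponents are polynomial in $k$ and $m$. No separation of the components, lower bound on the weights, log-concavity or decay of correlations is assumed.
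\end{abstract}
\end{frontmatter}

\section{Introduction}

A Markov random field is a multivariate distribution whose conditional dependences are described by a graph. When the graph is sparse, the field can often be learned in polynomial time from a sample whose size is only logarithmic in the number $d$ of variables. See \citet{mb06} for Gaussian fields, \citet{b15} and \citet{km17} for discrete fields, and \citet{ssw21} for bounded continuous fields. In this paper the log density is a polynomial of arbitrary degree, and the observations come without labels from a mixture of several such fields, each with its own unknown graph.

Evaluating the likelihood is NP-hard already for one field of this type \citep{p23}. The usual remedy is an integration by parts, which removes the normalizing constant and leaves equations that are linear in the parameters. This idea underlies the moment recursions of \citet{ckc83}, the variational estimators of \citet{ag93} and the score matching of \citet{h05}. For a single polynomial exponential family, \citet{p23} and \citet{s26} gave asymptotic and finite-sample guarantees that are polynomial in $d$. For a mixture the linearity is lost, because the gradient of the log density depends on the weights and on all the normalizing constants.

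Mixtures are well understood when the components are Gaussian. Any fixed number of them can be learned in polynomial time \citep{mv10,bs10,b22}, and \citet{hp15} estimated two components entrywise from order $\log d$ observations. These methods use closure under projection or explicit formulas for the moments, and both are missing for potentials of degree above two. For mixtures of graphical models, \citet{a12} treated discrete fields under rank conditions and with a variable that is isolated in every graph, while \citet{h18} analysed an EM-type algorithm for Gaussian fields from a good starting point. \citet{mh19} estimated non-normalized mixtures by a non-convex contrastive criterion; see also \citet{ss26} for recent work on mixtures of exponential families. To our knowledge it has remained open, even for two components of degree four, whether a mixture of such fields can be learned in polynomial time from order $\log d$ observations.

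We first restore linearity by raising the order of the variational equation. A mixture of $k$ components is annihilated by a differential operator of order at most $k$, and the coefficients of this operator satisfy unbiased linear estimating equations. The underlying observation is known in one dimension: \citet{ba09} recovered annihilating operators from exact moments, and \citet{agg22} noted that the operator of a mixture does not depend on its weights. Differential operators were also used by \citet{lm21} to isolate Gaussian components, and Wronskians by \citet{vp75} to count zeros of exponential sums. What is new here is a stability estimate that is independent of $d$ and remains valid when components nearly coincide.

We then use this estimate to answer the question above affirmatively, for any fixed number of components and any fixed degree. The estimator needs only linear programming, interpolation and searches over grids of dimension at most $m+1$. It never computes a normalizing constant or simulates from a model.

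\section{Background and main results}

\subsection{Polynomial Markov random fields}\label{sec:model}

Let $\cP_n$ be the space of real polynomials on $\R^d$ of degree at most $n$. For a polynomial $Q$, we write $\|Q\|$ for the sum and $\|Q\|_\infty$ for the maximum of the absolute values of its coefficients. Note that $\|QQ'\|\le\|Q\|\|Q'\|$. We put $\Gamma_n=\{\gamma\in\{0,1,\dots\}^d:\sum_i\gamma_i\le n\}$ and use this set both for multi-indices and for points of $\R^d$.

Fix $m\ge2$. A \emph{potential} is a polynomial $V\in\cP_m$ with $V(0)=0$. Its graph joins $i\ne l$ when $\partial_i\partial_lV\neq0$. If $e^{-V}$ is integrable, the normalized density $p_V\propto e^{-V}$ is Markov with respect to this graph. We observe independent copies of a vector $X$ with density
\begin{equation}\label{eq:mix}
p=\sum_{j=1}^k w_j\,p_{V_j},\qquad w_j\ge0,\quad\sum_jw_j=1 .
\end{equation}
Expectations under $p$ and $p_{V_j}$ are denoted by $\EE$ and $\EE_j$. The following is assumed for known integers $B\ge2$ and $D\ge1$.

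\medskip\noindent
\textbf{(A)} For every $j$, $\|V_j\|_\infty\le B$, the graph of $V_j$ has maximal degree at most $D$, and $\EE_j\exp(|X_i|/B)\le2$ for all $i$.
\medskip

By H\"older's inequality, (A) gives $\EE_j|X^\alpha|\le2\,n!\,B^n$ for $\alpha\in\Gamma_n$.

Put $\Lambda=DB$. The letter $c$ denotes a positive number, bounded by a universal polynomial in $k$ and $m$, which may change at each occurrence. We write $a\lesssim b$ for $a\le\Lambda^cb$. Thus $2^c$, $c!$ and $D^c$ are all $\lesssim1$, and \emph{the dimension $d$ never enters an implied constant}. Every degree and every length of an induction below is at most $c$, so such estimates can be chained. In particular $\EE_j|Q|\lesssim\|Q\|$ for $Q\in\cP_c$.

Let $G$ be the union of the $k$ graphs. For $y\in\R^d$, let $N(y)$ consist of the support of $y$ and its neighbours in $G$. We call $y\neq0$ \emph{short} if it has at most $c$ non-zero coordinates, each at most $c$ in absolute value. In that case $|N(y)|\lesssim1$.

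\subsection{Variational equations for mixtures}

Fix a direction $y\ne0$ and write $\partial=\partial_y=y\cdot\nabla$. An \emph{operator along $y$} is an expression $L=\sum_ra_r\partial^r$ with polynomial coefficients. We define
\[
\|L\|=\sum_r\|a_r\|,\qquad L^*h=\sum_r(-\partial)^r(a_rh),\qquad L[V]=e^{V}Le^{-V}=\sum_ra_r(\partial-\partial V)^r1 .
\]
The polynomial $L[V]$ depends on $V$ only through $\partial V$. Let $n_0=mk^2$, and let $\cD_y$ be the space of operators along $y$ of order at most $k$ with coefficients in $\cP_{n_0}$.

Write $\Wr(f_1,\dots,f_s)=\det(\partial^{i-1}f_j)_{i,j\le s}$. Given $k$ potentials, keep one from each class with the same $\partial V_j$, say $V_1,\dots,V_s$. Their \emph{Wronskian operator} along $y$ is
\begin{equation}\label{eq:wop}
Lf=e^{V_1+\dots+V_s}\,\Wr(e^{-V_1},\dots,e^{-V_s},f).
\end{equation}
The theorems that follow are proved in the appendices.

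\begin{theorem}\label{thm:VE}
Consider mixtures \eqref{eq:mix} whose components have moments of all orders.
\begin{enumerate}
\item[(i)] For every operator $L$ along $y$ and every polynomial $h$,
\begin{equation}\label{eq:VE}
\EE\,L^*h(X)=\sum_{j=1}^kw_j\,\EE_j\{h(X)\,L[V_j](X)\}.
\end{equation}
\item[(ii)] The operator \eqref{eq:wop} is a non-zero element of $\cD_y$ and satisfies $L[V_j]=0$ for all $j$. Hence $\EE\,L^*h(X)=0$ for all polynomials $h$.
\item[(iii)] Two mixtures with the same moments up to order $2k(2k-1)(m-1)$ have the same mixing measure $\sum_jw_j\delta_{V_j}$.
\end{enumerate}
\end{theorem}

For $k=1$, part (ii) is the familiar identity $\EE(h\,\partial V-\partial h)=0$. For every $k$ it is linear in the coefficients of $L$.

\subsection{Sensitivity of the equations}

We need a converse to Theorem~\ref{thm:VE}(ii): an approximate solution of the estimating equations should nearly annihilate each component separately.

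For a set $T$ of indices and a polynomial $Q$, let $Q^T$ be the random polynomial in $(x_i)_{i\in T}$ obtained by substituting $X_l$ for $x_l$ when $l\notin T$. Operators $L^T$ are defined coefficientwise. If $Q$ involves only variables in $T$, then $Q^T=Q$.

\begin{theorem}\label{thm:sens}
Assume (A). There is an integer $n_1\le c$, depending only on $k$ and $m$, such that the residual
\[
\res(L)=\max_{\alpha\in\Gamma_{n_1}}|\EE\,L^*x^\alpha|
\]
has the following property. Let $y$ be short and let $T\supseteq N(y)$ with $|T|\lesssim1$. If $L\in\cD_y$, $\|L\|\le1$ and $\res(L)\le\sigma$ for some $\sigma\in(0,1]$, then
\[
w_j\,\EE_j\big\|L[V_j]^T\big\|\lesssim\sigma^{1/c},\qquad j=1,\dots,k .
\]
\end{theorem}

We emphasize that the coefficients of $L$ may involve all $d$ variables, and that the $V_j$ may be arbitrarily close to each other.

\section{Estimation of potentials and weights}

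Components that nearly coincide cannot be told apart, and components of very small weight cannot be seen. The guarantee therefore allows the former to be merged and the latter to be dropped. We write $w(J)=\sum_{j\in J}w_j$.

\begin{theorem}\label{thm:main}
Assume (A) and let $\varepsilon,\theta\in(0,1)$. The estimator of Section~\ref{sec:alg} uses
\[
(DB/\varepsilon)^{c}\,\log(2d/\theta)
\]
observations and runs in time $(dB/\varepsilon)^c\log(2/\theta)$, where $c$ is polynomial in $k$ and $m$. It returns $r\le k$ pairs $(\hat w_l,\hat V_l)$. With probability at least $1-\theta$, there is a partition of $\{1,\dots,k\}$ into possibly empty sets $J_0,\dots,J_r$ such that
\[
\|\hat V_l-V_j\|_\infty\le\varepsilon\quad(j\in J_l,\ l\ge1),\qquad w(J_0)+\sum_{l=1}^r|\hat w_l-w(J_l)|\le\varepsilon .
\]
\end{theorem}

Here we take $D\le d$, and an arithmetic operation on the observations counts as one step. Under the usual signal strength conditions the graphs are recovered exactly.

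\begin{corollary}
Assume (A), and suppose that the $V_j$ are distinct. Suppose also that all weights, all non-zero coefficients of the $V_j$ (in absolute value) and all distances $\|V_i-V_j\|_\infty$, $i\neq j$, are at least $3\varepsilon$. With the sample size, time and probability of Theorem~\ref{thm:main}, one recovers the set of monomials, and hence the graph, of every component.
\end{corollary}

\begin{proof}
In Theorem~\ref{thm:main}, $J_0$ must be empty and each $J_l$ has at most one element. The set $J_l$ is non-empty exactly when $\hat w_l>3\varepsilon/2$. For these $l$, keep the monomials of $\hat V_l$ whose coefficients exceed $3\varepsilon/2$ in absolute value.
\end{proof}

\begin{remark}
The tail condition in (A) does not restrict the strength of the dependence. Let $m$ be even and $V=\sum_ix_i^m+R$, with $R\in\cP_{m-1}$ and $\|\partial_iR\|\le B_0$ for all $i$. For even $s\ge m$, let $M_s$ be the largest $L^s$ norm of a coordinate under $p_V$. If $M_s\ge1$, integration by parts against $x_i^{s-m+1}$ gives $mM_s^s\le sM_s^{s-m}+B_0M_s^{s-1}$. Thus $M_s\le\max(1,s^{1/m},B_0)$, and the tail condition holds with $B$ of order $1+B_0$. This covers multi-well fields such as the lattice $\varphi^4$ model with arbitrarily strong couplings.
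\end{remark}

\begin{remark}
The data enter only through moments of order at most $c$. The same conclusion therefore holds in any observation scheme in which these moments can be estimated to accuracy $(\varepsilon/\Lambda)^c$.
\end{remark}

\section{Construction of the estimator}\label{sec:alg}

The estimator depends on an integer $K=\Lambda^c$ and on tolerances
\begin{equation}\label{eq:tol}
\varepsilon\gg\Delta\gg\delta\gg\rho\gg\kappa\gg\zeta\gg\xi\gg\eta .
\end{equation}
First $K$ is fixed, with a sufficiently large $c$. Then each tolerance is chosen, from left to right, as a power of two of size $(a/\Lambda)^c$, where $a$ is the preceding one and $c$ is sufficiently large. Since there are seven steps, $\eta\ge(\varepsilon/\Lambda)^c$.

Each moment of order at most a sufficiently large $n_2\le c$ is estimated by a median of means and rounded to a multiple of $\eta/2$. Let $\hat\EE$ be the resulting linear functional on $\cP_{n_2}$, and define $\hres(L)$ like $\res(L)$ with $\hat\EE$ in place of $\EE$.

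\subsection{The union graph}\label{sec:s1}

Let $M=2\,n_0!\,B^{n_0}$, and let $e_i$ be the $i$th unit vector. For $l\ne i$, say that $l$ is \emph{dispensable} for $i$ if there is $L=\sum_ra_r\partial_i^r\in\cD_{e_i}$, with coefficients free of $x_l$, such that for some $r\le k$ and $\beta\in\Gamma_{n_0}$
\begin{equation}\label{eq:disp}
\|L\|\le K,\qquad\hres(L)\le K^2\eta,\qquad\|\nabla^\beta a_r-1\|\le1/(2M).
\end{equation}
For given $r$ and $\beta$ this is a linear program. The graph $\hat G$ joins $i$ and $l$ unless each is dispensable for the other. Define $\hat N(y)$ like $N(y)$, using $\hat G$.

\subsection{Values of the potentials}\label{sec:s2}

For short $y$ we next approximate the unordered set $\{V_1(y),\dots,V_k(y)\}$. Let $\mathcal C(y)$ be the polytope of operators $L\in\cD_y$ whose coefficients involve only variables in $\hat N(y)$ and which satisfy $\|L\|\le1$ and $\hres(L)\le\zeta$. Let $O(y)$ be the set of points $\rho\gamma$, where $\gamma\in\Gamma_{n_0}$ is supported in $\hat N(y)$. For $o\in O(y)$, the restriction of $L$ to the line through $o$ is
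\[
L_o=\sum_ra_r(o+ty)\,(\mathrm d/\mathrm dt)^r .
\]

Let $\mathcal U$ be the set of univariate polynomials of degree at most $m$ with coefficients in $\zeta\mathbb Z\cap[-K,K]$. Say that $u\in\mathcal U$ \emph{passes at $o$} if $u(0)=0$ and $\|L_o[u]\|_\infty\le\kappa$ for all $L\in\mathcal C(y)$. This is again decided by linear programming. Put $A(0)=\{0\}$ and
\[
A(y)=\{b\in\delta\mathbb Z:\text{for each }o\in O(y),\text{ some }u\text{ passing at }o\text{ has }|u(1)-b|\le\delta\}.
\]

\subsection{Matching the values}\label{sec:s3}

Values at different points are matched through a common anchor point. This is in the spirit of \citet{mv10} and \citet{hp15}, and uses the agreement argument of \citet{alrs98}.

For $z\in\Gamma_{n_0}$ and $\gamma\in\Gamma_m$, let $A(z,\gamma)$ be the set of pairs $(q(0),q(1))$, where $q\in\mathcal U$ satisfies
\[
\mathrm{dist}\big\{q(s),\,A(z+s(\gamma-z))\big\}\le\delta,\qquad s=0,\tfrac1{km},\tfrac2{km},\dots,1 .
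\]
Choose an \emph{anchor}, that is, a point $z\in\Gamma_{n_0}$ such that
\begin{equation}\label{eq:anchor}
|v-v'|\le K(|b-b'|+\delta)\quad\text{for all }\gamma\in\Gamma_m\text{ and }(b,v),(b',v')\in A(z,\gamma).
\end{equation}

Take a maximal subset of $A(z)$ whose elements are more than $6\delta$ apart. For each $b$ in this subset and each $\gamma\in\Gamma_m$, pick $(b',v_\gamma)\in A(z,\gamma)$ with $|b'-b|\le8\delta$. Discard $b$ if this is impossible for some $\gamma$. Otherwise interpolate the values $v_\gamma$ by a polynomial in $\cP_m$, and delete its constant term and all monomials whose variables do not form a clique of $\hat G$. Let $U_1,\dots,U_s$ be the distinct polynomials obtained.

\subsection{The weights}\label{sec:s4}

Link $a$ and $b$ when $\|U_a-U_b\|_\infty\le\Delta$, and call the connected components \emph{groups}. Choose $y\in\Gamma_{n_0}\setminus\{0\}$ to maximize
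\begin{equation}\label{eq:dir}
\min_{a\ne b}\,|U_a(y)-U_b(y)|\big/\|U_a-U_b\|_\infty
\end{equation}
(any $y$ will do if $s=1$).

For a group $C$, let $\hat V_C$ be one of the $U_a$ with $a\in C$. Let $P_C$ and $\Omega$ be the operator along $y$ and the polynomial constructed in Lemma~\ref{lem:iso} for $U_1,\dots,U_s$, the set $C$ and $n=0$. Let $\omega x^\beta$ be a term of $\Omega$ with largest $|\omega|$. Define $g_U$ by \eqref{eq:g}, with this $\beta$, with $n=\deg\Omega$, and with $T$ the set of variables in $\Omega$. The estimator returns the pairs $(\hat w_C,\hat V_C)$, where
\begin{equation}\label{eq:w}
\hat w_C=\omega^{-1}\,\hat\EE\,P_C^*\,g_{\hat V_C}.
\end{equation}
If one of the steps cannot be completed, or if a computed quantity violates the size bounds proved in \ref{app:main}, the estimator stops with an arbitrary output.

\section{Discussion}

We have shown that mixtures of sparse polynomial Markov random fields can be learned in polynomial time, with the logarithmic dependence on $d$ that is familiar from a single field. The proof never compares the distributions of two components with close potentials. This matters, since at low temperature a small change of the potential can change local moments substantially.

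The general form of the bounds cannot be improved much. The factor $\log d$ is needed already for one Gaussian field \citep{wwr10}, and the exponent of $1/\varepsilon$ must grow with $k$ already for univariate Gaussian mixtures \citep{mv10}. When $D$ is unrestricted, statistical query algorithms need complexity $d^{\Omega(k)}$ \citep{dks17}. Our exponents are, however, large and have not been optimized, and we make no claim about practical sample sizes. It would be interesting to find the optimal exponents, and to decide whether the exponent of $d$ in the running time can be made independent of $k$ for bounded $D$.

\appendix

\section{Polynomials and Wronskians}\label{app:aux}

A polynomial is \emph{local} if it has degree at most $c$ and involves at most $\Lambda^c$ variables. For local $Q$ we have $\|Q\|\lesssim\|Q\|_\infty$. A potential $U$ is \emph{admissible} if $\|U\|_\infty\lesssim1$ and its graph is contained in $G$. If $U$ is admissible and $y$ is short, then $\partial_yU$ involves only variables in $N(y)$, and $\|\partial_yU\|\lesssim\|U\|_\infty$.

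\begin{lemma}\label{lem:poly}
Let $n,s\le c$.
\begin{enumerate}
\item[(a)] For $Q\in\cP_n$, $\|Q\|_\infty\lesssim\max_{\gamma\in\Gamma_n}|Q(\gamma)|\lesssim\|Q\|_\infty$.
\item[(b)] If $Q_1,\dots,Q_s$ are non-zero and their degrees sum to at most $n$, then $\prod_i\|Q_i\|_\infty\lesssim\|\prod_iQ_i\|_\infty$. Moreover, some $\gamma\in\Gamma_n$ satisfies $|Q_i(\gamma)|\gtrsim\|Q_i\|_\infty$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
A point of $\Gamma_n$ has at most $n$ non-zero coordinates, which gives the upper bound in (a). To bound one coefficient of $Q$, set to zero the variables that do not occur in its monomial, and apply Newton's interpolation formula on $\Gamma_n$ in the at most $n$ remaining variables.

For (b) we use Gelfond's inequality \citep[Lemma 1.6.11]{bg06}: $\prod_i\|Q_i\|_\infty\le2^\nu\|\prod_iQ_i\|_\infty$, where $\nu$ is the sum of the partial degrees of the product. Select a largest term of each $Q_i$ and set all variables outside these terms to zero. This preserves each $\|Q_i\|_\infty$, does not increase the norm of the product, and leaves $\nu\le n^2$. The last assertion follows by applying the lower bound in (a) to the product and the upper bound to the other factors.
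\end{proof}

In particular $\|Q\|\|Q'\|\lesssim\|QQ'\|$ for local $Q,Q'$. We use this repeatedly below.

\begin{lemma}\label{lem:g}
Assume (A). Let $|T|\lesssim1$ and $n\le c$, and let $\beta\in\Gamma_n$ be supported in $T$. For admissible $U$ put
\begin{equation}\label{eq:g}
g_U=\frac{e^{U}}{\beta!}\sum_\alpha(-\nabla)^{\alpha+\beta}\Big\{\frac{(-x)^\alpha}{\alpha!}\,e^{-U}\Big\},
\end{equation}
where $\alpha$ is supported in $T$ and $\alpha+\beta\in\Gamma_n$. Then $g_U$ is a polynomial, $\|g_U\|\lesssim1$ and $\|g_U-g_{U'}\|\lesssim\|U-U'\|_\infty$. For $H\in\cP_n$, the conditional expectation $\EE_j(Hg_{V_j}\mid X_l,\,l\notin T)$ is the coefficient of $x^\beta$ in $H^T$. Consequently
\begin{equation}\label{eq:anti}
\EE_j\|H^T\|\lesssim(\EE_jH^2)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The norm bounds hold because $g_U$ is a polynomial expression in the $x_i$ and the derivatives of the $\partial_iU$, $i\in T$. By Taylor's formula in the variables of $T$, the coefficient in question equals
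\[
\frac1{\beta!}\sum_\alpha\frac{(-x)^\alpha}{\alpha!}\nabla^{\alpha+\beta}H(x),
\]
whatever the values of these variables. Integrate this against the conditional density and move the derivatives off $H$. All terms are integrable, so there are no boundary terms. The absolute value of each coefficient of $H^T$ thus has expectation at most $\EE_j|Hg_{V_j}|\lesssim(\EE_jH^2)^{1/2}$. Summing over $\beta$ gives \eqref{eq:anti}.
\end{proof}

We turn to Wronskians along a short direction $y$. Consider at most $c$ functions $f_j=Q_je^{-V_j}$, where now $Q_j$ and $V_j$ are any polynomials such that $Q_j$ and $\partial V_j$ are local and $\|\partial V_j\|\lesssim1$. For an ordered set $S$ of indices and a list $I$ of $|S|$ orders of differentiation, each at most $c$, define the local polynomial
\[
W_S^I=e^{\sum_{j\in S}V_j}\det(\partial^if_j)_{i\in I,\,j\in S}.
\]
Write $W_S$ when $I=(0,\dots,|S|-1)$, put $W_\emptyset=1$, and let $Sa$ denote $S$ with $a$ appended. The operator
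\[
L_Sf=e^{\sum_{j\in S}V_j}\,\Wr\big((f_j)_{j\in S},f\big)
\]
has leading coefficient $W_S$. It annihilates $f_j$ for $j\in S$, and $L_Sf_a=W_{Sa}e^{-V_a}$.

We use three classical facts. First, linearly independent analytic functions of one variable have a non-zero Wronskian. Second, the functions $t^ae^{-v_j(t)}$ are linearly independent when the $v_j$ are polynomials with distinct derivatives. Third, with $F=(f_j)_{j\in S}$, Jacobi's identity states that $\Wr(F)\Wr(F,f,f')=\Wr\{\Wr(F,f),\Wr(F,f')\}$. In our notation it reads
\begin{equation}\label{eq:J1}
W_S\,L_{Sa}f=W_{Sa}\,\partial(L_Sf)-(\partial W_{Sa}-W_{Sa}\,\partial V_a)\,L_Sf .
\end{equation}
Taking $f=f_b$ gives
\begin{equation}\label{eq:J2}
W_SW_{Sab}=W_{Sa}W_{Sb}\,\partial(V_a-V_b)+W_{Sa}\,\partial W_{Sb}-W_{Sb}\,\partial W_{Sa}.
\end{equation}

\begin{lemma}\label{lem:wr}
Suppose the $f_j$ are linearly independent on some line parallel to $y$, so that every $W_S$ is non-zero.
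\begin{enumerate}
\item[(a)] $\|W_S^I\|\lesssim\|W_S\|$ for all $S$ and $I$.
\item[(b)] Let $C,C'$ be disjoint, and suppose $\|\partial(V_a-V_b)\|\ge\tau$ for all $a\in C$ and $b\in C'$, where $0<\tau\le1$. Then $\|W_{C\cup C'}\|\gtrsim\tau^c\|W_C\|\|W_{C'}\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:J1}, $\|W_S\|\|L_{Sa}\|\lesssim\|W_{Sa}\|\|L_S\|$. Induction on $|S|$ gives $\|L_S\|\lesssim\|W_S\|$. Let $s=|S|\ge1$ and $\Omega=W_S/\|W_S\|$. The equation $L_Sf_j=0$ then expresses $\Omega\,\partial^sf_j$ as a combination of lower derivatives, with coefficients of norm $\lesssim1$ that do not depend on $j\in S$.

We claim that, for $i\le c$ and $j\in S$,
\[
\Omega^i\partial^if_j=R_if_j,\qquad R_i=\sum_{l<s}b_{il}\partial^l,\qquad\|b_{il}\|\lesssim1 .
\]
This is trivial for $i=0$. For the induction step write
\[
\Omega^{i+1}\partial^{i+1}f_j=\Omega\,\partial(R_if_j)-i(\partial\Omega)R_if_j
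\]
and eliminate $\Omega\,\partial^sf_j$. Taking determinants gives $\Omega^{\sum_{i\in I}i}\,W_S^I=\det(b_{il})_{i\in I,\,l<s}\,W_S$. Part (a) now follows from Lemma~\ref{lem:poly}(b).

(b) We first show that non-zero local polynomials $F,H,U$ with $\|U\|\ge\tau$ satisfy
\begin{equation}\label{eq:two}
\|R\|\gtrsim\tau^c\|F\|\|H\|,\qquad\text{where }R=FHU+F\,\partial H-H\,\partial F .
\end{equation}
Let $n\ge1$ bound the sum of the three degrees, and choose $\gamma$ for $F,H,U$ as in Lemma~\ref{lem:poly}(b). The restrictions of the three polynomials to $t\mapsto\gamma+ty$ have at most $n$ complex roots in total. Put
\[
\ell=2n(2n+1)^n/|U(\gamma)|\lesssim1/\tau .
\]
One of the points $t=0,2\ell,\dots,2n\ell$ is at distance at least $\ell$ from all the roots. For this $t$ and every root $t_0$ we have $|t_0|\le(2n+1)|t-t_0|$. Hence, at $x=\gamma+ty$, each of $|F|,|H|,|U|$ is at least $(2n+1)^{-n}$ times its value at $\gamma$. At the same point,
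\[
|\partial F/F|+|\partial H/H|\le n/\ell\le|U|/2 .
\]
Therefore $|R(x)|\ge|FHU(x)|/2\gtrsim\tau\|F\|\|H\|$. The coordinates of $x$ are $\lesssim1/\tau$ in absolute value and $\deg R\le n$, so \eqref{eq:two} follows.

Combining \eqref{eq:J2} and \eqref{eq:two}, we obtain for $a\in C$, $b\in C'$ and any $S$ not containing $a,b$,
\[
\|W_{Sab}\|/\|W_{Sb}\|\gtrsim\tau^c\,\|W_{Sa}\|/\|W_S\| .
\]
Start from $S\subseteq C\setminus\{a\}$ and add the elements of $C'$ one at a time. This gives
\[
\|W_{S\cup C'\cup\{a\}}\|/\|W_{S\cup C'}\|\gtrsim\tau^c\,\|W_{Sa}\|/\|W_S\| .
\]
Multiplying these inequalities as $S$ grows from $\emptyset$ to $C$ proves (b).
\end{proof}

Part (b) needs no separation inside $C$ or inside $C'$. This is what permits nearly coinciding components in the next lemma.

\begin{lemma}\label{lem:iso}
Let $y$ be short, $n\le c$, and let $U_1,\dots,U_s$, $s\le k$, be admissible. Let $C\subseteq\{1,\dots,s\}$ satisfy $\|\partial(U_a-U_b)\|\ge\tau$ for $a\in C$ and $b\notin C$, where $0<\tau\le1$. Then there are a polynomial $\Omega$ and an operator $P$ along $y$, both involving only variables in $N(y)$, such that $\|\Omega\|=1$, $\|P\|\lesssim\tau^{-c}$ and
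\begin{equation}\label{eq:iso}
P(Qe^{-U_a})=\mathbf 1(a\in C)\,\Omega\,Qe^{-U_a},\qquad Q\in\cP_n,\ a=1,\dots,s .
\end{equation}
Their degrees and the order of $P$ are bounded by a polynomial in $k,m,n$.
\end{lemma}

\begin{proof}
Operators along $y$ commute with multiplication by functions that are constant along $y$. We may therefore assume that the $\partial U_a$ are distinct. For the same reason it is enough to treat $Q=1,x_i,\dots,x_i^n$, where $y_i\ne0$. Enumerate the resulting functions $Qe^{-U_a}$ as $(f_j)_{j\in J}$. Let $J_1$ index those with $a\in C$, and put $J_2=J\setminus J_1$. The $f_j$ are linearly independent on a generic line parallel to $y$.

In the determinant defining $W_J$, replace the row of derivatives of order $r$ by $(\mathbf 1(j\in J_1)f_j)_{j\in J}$, and call the resulting polynomial $P_r$. By Cramer's rule,
\[
\sum_{r<|J|}P_r\,\partial^rf_j=\mathbf 1(j\in J_1)\,W_J\,f_j .
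\]
Laplace expansion along the columns in $J_1$ writes $P_r$ as a sum of at most $2^{|J|}$ terms, each equal to zero or to some $\pm W_{J_1}^IW_{J_2}^{I'}$. Lemma~\ref{lem:wr} then gives
\[
\|P_r\|\lesssim\|W_{J_1}\|\|W_{J_2}\|\lesssim\tau^{-c}\|W_J\| .
\]
Take $P=\sum_rP_r\partial^r/\|W_J\|$ and $\Omega=W_J/\|W_J\|$.
\end{proof}

\section{Proof of Theorem~\ref{thm:VE}}

\begin{proof}
For every polynomial $H$, both $Hp_{V_j}$ and $\partial(Hp_{V_j})$ are integrable, so the latter has integral zero. Repeated integration by parts gives $\EE_jL^*h=\int h\,Lp_{V_j}=\EE_j(hL[V_j])$, which proves (i).

For (ii), note that $e^V\partial^re^{-V}$ has degree at most $(m-1)r$. The coefficients of \eqref{eq:wop} therefore have degree at most $(m-1)k(k+1)/2\le n_0$. The leading coefficient is non-zero by the classical facts recalled in \ref{app:aux}. Finally $L[V_j]=0$ for the retained potentials, and hence for all $j$, because $L[V]$ depends only on $\partial V$.

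For (iii), suppose that the mixing measures differ. The difference of the two densities is then $F=\sum_{j=1}^s\lambda_je^{-V_j}$, with $1\le s\le2k$, distinct potentials $V_j$ and all $\lambda_j\ne0$. Choose $y$ so that the $\partial V_j$ are distinct. With $f_j=e^{-V_j}$, let $L=L_{\{1,\dots,s-1\}}$ and $W=W_{\{1,\dots,s\}}\neq0$. Both $W$ and the coefficients of $L$ have degree at most $(m-1)s(s-1)/2$. Thus $L^*W$ has degree at most $2k(2k-1)(m-1)$, while
\[
\int F\,L^*W=\int W\,LF=\lambda_s\int W^2e^{-V_s}\ne0 .
\]
Hence some moment of at most this order differs.
\end{proof}

\section{Proof of Theorem~\ref{thm:sens}}

\begin{proof}
Put $Q_i=L[V_i]$ and $n=n_0+km$, so that $Q_i\in\cP_n$ and $\|Q_i\|\lesssim1$. Fix $j$ and $\tau\in(0,1]$. Link $i$ and $l$ when $\|\partial(V_i-V_l)\|<\tau$, and let $C$ be the connected component of $j$. Then $\|Q_i-Q_j\|\lesssim\tau$ for $i\in C$.

Take $P$ and $\Omega$ from Lemma~\ref{lem:iso}, and put $h=P^*(\Omega Q_j)$. We have $\|h\|\lesssim\tau^{-c}$. The degree of $h$ is bounded by a polynomial in $k$ and $m$, and we take this bound as $n_1$. By \eqref{eq:VE}, a further integration by parts and \eqref{eq:iso},
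\[
\EE\,L^*h=\sum_iw_i\int\Omega Q_j\,P(Q_ip_{V_i})=\sum_{i\in C}w_i\,\EE_i(\Omega^2Q_jQ_i).
\]
Replacing $Q_i$ by $Q_j$ changes the last sum by $\lesssim\tau$ and makes all its terms non-negative. Since $|\EE L^*h|\le\|h\|\sigma$, it follows that
\[
w_j\,\EE_j(\Omega^2Q_j^2)\lesssim\tau+\tau^{-c}\sigma .
\]

The polynomial $\Omega$ involves only variables in $T$. Hence $(\Omega Q_j)^T=\Omega\,Q_j^T$, and $\|Q_j^T\|\lesssim\|(\Omega Q_j)^T\|$ by Lemma~\ref{lem:poly}(b). Now \eqref{eq:anti} and $w_j\le1$ give
\[
\big(w_j\,\EE_j\|Q_j^T\|\big)^2\lesssim\tau+\tau^{-c}\sigma .
\]
Choosing $\tau=\sigma^{1/(c+1)}$ completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}

\begin{proof}
There are at most $(d+1)^{n_2}$ moments to estimate, and each monomial has variance $\lesssim1$. The median of means is therefore $\eta/2$-accurate for all of them, with probability at least $1-\theta$, once the sample size is $\Lambda^c\eta^{-2}\log(2d/\theta)$. This is of the stated form. On this event,
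\begin{equation}\label{eq:acc}
|\hat\EE Q-\EE Q|\le\eta\|Q\|\quad(Q\in\cP_{n_2}),\qquad|\hres(L)-\res(L)|\lesssim\eta\|L\| ,
\end{equation}
where $L\in\cD_y$ and $y$ is short. The rest of the argument is deterministic. Call $j$ \emph{heavy} if $w_j\ge\delta$.

\medskip\noindent
\emph{Step 1: $\hat G\subseteq G$, and $\hat G$ joins $i\neq l$ whenever some $j$ has $w_j\ge\xi$ and $\|\partial_i\partial_lV_j\|\ge\xi$.}

Suppose $i$ and $l$ are not adjacent in $G$. The Wronskian operator $L$ along $e_i$ then has local coefficients free of $x_l$, and $\res(L)=0$. For $\lambda\ge1$, choose $(r,\beta)$ to maximize $\lambda^{|\beta|}$ times the absolute coefficient of $x^\beta$ in $a_r$. Rescale $L$ so that $\nabla^\beta a_r(0)=1$. All coefficients are then at most $\lambda^{n_0}$ in absolute value, and those of monomials of degree above $|\beta|$ are at most $1/\lambda$. Hence $\|\nabla^\beta a_r-1\|\lesssim1/\lambda$. Taking $\lambda=\Lambda^c$ and then $K$ large, \eqref{eq:acc} shows that \eqref{eq:disp} holds. By symmetry $\hat G\subseteq G$.

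Now let $w_j\ge\xi$ and $\|\partial_i\partial_lV_j\|\ge\xi$. We claim that every $L\in\cD_{e_i}$ with local coefficients free of $x_l$ satisfies
\begin{equation}\label{eq:free}
\|L[V_j]\|\gtrsim\xi^c\|L\| .
\end{equation}
To see this, let $V^{(0)},\dots,V^{(k)}$ be obtained from $V_j$ by replacing $x_l$ with $k+1$ different new variables. Then $\|\partial_i(V^{(a)}-V^{(b)})\|\ge\xi/m$ for $a\ne b$. By Lemma~\ref{lem:wr}(b), the polynomial $W_{\{0,\dots,k\}}$ associated with the functions $e^{-V^{(a)}}$ has norm $\gtrsim\xi^c$. It is the determinant of the linear system
\[
\sum_{r=0}^ka_r\,(\partial_i-\partial_iV^{(a)})^r1=L[V^{(a)}],\qquad a=0,\dots,k,
\]
in the unknowns $a_r$. The entries of the matrix have norm $\lesssim1$. Since $L$ is free of $x_l$, each right-hand side has norm $\|L[V_j]\|$. Cramer's rule and Lemma~\ref{lem:poly}(b) give \eqref{eq:free}.

Suppose that $l$ were dispensable for $i$, with $L,r,\beta$ as in \eqref{eq:disp}. Let $T$ be the union of $N(e_i)$ and the support of $\beta$. The constant term of $(\nabla^\beta a_r)^T$ differs from $1$ by at most $1/2$ in $\EE_j$-mean, by \eqref{eq:disp} and the choice of $M$. Hence $\EE_j\|L^T\|\gtrsim1$. Moreover $L[V_j]^T=L^T[V_j]$. Applying \eqref{eq:free} to $L^T$ and Theorem~\ref{thm:sens} to $L/K$, we find
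\[
\xi^{c}\lesssim w_j\,\EE_j\|L[V_j]^T\|\lesssim\eta^{1/c}.
\]
This contradicts $\eta\ll\xi$.

\medskip\noindent
\emph{Step 2: for heavy $j$, $A(y)$ contains a point within $\delta/2$ of $V_j(y)$. Every point of $A(y)$ is within $3\delta$ of some $V_j(y)$.}

The case $y=0$ is trivial, so let $y$ be short. For $o\in O(y)$ put $v_{j,o}(t)=V_j(o+ty)-V_j(o)$. Then $\|v_{j,o}\|\lesssim1$, and $|v_{j,o}(1)-V_j(y)|\lesssim\rho$, so the latter difference is at most $\delta/4$.

Let $j$ be heavy and $L\in\mathcal C(y)$. By Step 1, $L[V_j]$ involves only variables in $N(y)$, and $\res(L)\le2\zeta$ by \eqref{eq:acc}. Theorem~\ref{thm:sens} with $T=N(y)$ gives $\|L[V_j]\|\lesssim\zeta^{1/c}/\delta$. Since $L_o[v_{j,o}](t)=L[V_j](o+ty)$ and $\zeta\ll\kappa$, the element of $\mathcal U$ obtained by rounding $v_{j,o}$ passes at $o$. This holds for every $o$, so the multiple of $\delta$ nearest to $V_j(y)$ belongs to $A(y)$.

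For the second assertion, let $V_j^\circ$ be $V_j$ with the variables outside $\hat N(y)$ set to zero. Step 1 shows that $\|\partial(V_j-V_j^\circ)\|\lesssim\xi$ whenever $w_j\ge\xi$. Let $L$ be the Wronskian operator of $V_1^\circ,\dots,V_k^\circ$ along $y$, scaled so that $\|L\|=1$. Then $w_j\|L[V_j]\|\lesssim\xi$ for all $j$. By \eqref{eq:VE} and \eqref{eq:acc}, $\hres(L)\lesssim\xi$, and so $L\in\mathcal C(y)$.

By Lemma~\ref{lem:wr}(a), the leading coefficient $W$ of $L$ has norm $\gtrsim1$. Lemma~\ref{lem:poly}(a), applied to $x\mapsto W(\rho x)$, provides $o\in O(y)$ with $|W(o)|\gtrsim\rho^{n_0}$. On the line $o+ty$ we have $V_j^\circ=V_j$. Up to the common scaling factor, $W(o+ty)$ is therefore the polynomial $W_S$ of the retained univariate functions $e^{-v_{j,o}}$, and $L_o[u]$ is the same polynomial with $e^{-u}$ appended. In particular the retained $v_{j,o}$ are distinct.

Suppose $u\in\mathcal U$, $u(0)=0$ and $|u(1)-v_{j,o}(1)|\ge\delta$ for all $j$. Then $\|u'-v_{j,o}'\|\ge\delta$, and Lemma~\ref{lem:wr}(b) in one variable gives
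\[
\|L_o[u]\|_\infty\gtrsim\delta^c|W(o)|\gtrsim\delta^c\rho^{n_0}.
\]
As $\kappa\ll\rho$, such a $u$ does not pass at $o$. Every $b\in A(y)$ is thus within $2\delta$ of some $v_{j,o}(1)$, and within $3\delta$ of $V_j(y)$.

\medskip\noindent
\emph{Step 3: the $U_a$ are admissible, $1\le s\le k$, and each heavy $j$ has an index $a(j)$ with $\|U_{a(j)}-V_j\|_\infty\lesssim\delta$.}

For heavy $j$, round the polynomial $t\mapsto V_j(z+t(\gamma-z))$ to an element of $\mathcal U$. By Step 2, this shows that $A(z,\gamma)$ contains a pair within $\delta$ of $(V_j(z),V_j(\gamma))$ in each coordinate.

Conversely, let $q$ define a pair in $A(z,\gamma)$. At each of the $km+1$ nodes, $q$ is within $4\delta$ of one of the $k$ polynomials $V_j(z+t(\gamma-z))$. The same $j$ occurs at $m+1$ nodes or more. By Lagrange interpolation, the pair is within $\Lambda^c\delta$ of $(V_j(z),V_j(\gamma))$.

Lemma~\ref{lem:poly}(b), applied to the non-zero differences $V_i-V_j$ with $i<j$, gives $z\in\Gamma_{n_0}$ such that
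\[
|V_i(\gamma)-V_j(\gamma)|\lesssim\|V_i-V_j\|_\infty\lesssim|V_i(z)-V_j(z)|\qquad\text{for all }i,j\text{ and }\gamma\in\Gamma_m .
\]
None of these constants depends on $K$. For $K$ large, this $z$ therefore satisfies \eqref{eq:anchor}, so an anchor exists.

Now let $z$ be any anchor. By Step 2, at most $k$ points of $A(z)$ can be mutually more than $6\delta$ apart, so $s\le k$. The $U_a$ are admissible by Lemma~\ref{lem:poly}(a) and $\hat G\subseteq G$. If $j$ is heavy, one of the selected points $b$ is within $6.5\delta$ of $V_j(z)$. For every $\gamma$, the set $A(z,\gamma)$ contains a pair within $\delta$ of $(V_j(z),V_j(\gamma))$, so $b$ is not discarded. Comparing $(b',v_\gamma)$ with this pair through \eqref{eq:anchor} gives $|v_\gamma-V_j(\gamma)|\lesssim\delta$.

By Lemma~\ref{lem:poly}(a), the interpolating polynomial is within $\Lambda^c\delta$ of $V_j$ in $\|\cdot\|_\infty$. By Step 1, the deleted monomials have coefficients smaller than $\xi$ in $V_j$, so the deletion preserves this bound. Finally $s\ge1$, because some weight is at least $1/k$.

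\medskip\noindent
\emph{Step 4: the weights.}

Let $J_0$ be the set of indices that are not heavy, so that $w(J_0)\le k\delta$. Let $J_C$ be the set of heavy $j$ with $a(j)\in C$. Then $\|\hat V_C-V_j\|_\infty\lesssim\Delta$ for $j\in J_C$.

By Lemma~\ref{lem:poly}(b), the maximum of \eqref{eq:dir} is $\gtrsim1$. Since $U(y)=\int_0^1(\partial_yU)(ty)\,\mathrm dt$ for every potential $U$, we get $\|\partial_y(U_a-U_b)\|\gtrsim\Delta$ for $a,b$ in different groups. Lemma~\ref{lem:iso} thus applies. It gives $\|P_C\|\lesssim\Delta^{-c}$ and $P_C[U_a]=\mathbf 1(a\in C)\,\Omega$. Also $|\omega|\gtrsim1$, because $\Omega$ is local and has norm one.

Write $g=g_{\hat V_C}/\omega$. By \eqref{eq:VE},
\[
\EE\,P_C^*g=\sum_jw_j\,\EE_j(g\,P_C[V_j]).
\]
The indices in $J_0$ contribute $\lesssim\delta\Delta^{-c}$ to this sum. For heavy $j$, replacing $P_C[V_j]$ by $P_C[U_{a(j)}]$ causes an error of the same size. What remains is $\sum_{j\in J_C}w_j\,\EE_j(g\Omega)$. Lemma~\ref{lem:g} gives $\EE_j(g_{V_j}\Omega)=\omega$, and $\|g_{\hat V_C}-g_{V_j}\|\lesssim\Delta$ for $j\in J_C$. Together with \eqref{eq:w} and \eqref{eq:acc}, this yields
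\[
|\hat w_C-w(J_C)|\lesssim\Delta+(\delta+\eta)\Delta^{-c}\lesssim\Delta .
\]
Since $\Delta\ll\varepsilon$, both inequalities of the theorem follow.

\medskip\noindent
\emph{Step 5: running time.}

The sets $\Gamma_n$, $n\le c$, have at most $(d+1)^c$ elements. The sets $O(y)$, $\mathcal U$, $A(y)$ and $A(z,\gamma)$ have at most $(\Lambda/\varepsilon)^c$ elements. Once the moments have been rounded, the estimator solves $(dB/\varepsilon)^c$ linear programs, each with rational data of total length at most $(dB/\varepsilon)^c$. The remaining operations are interpolation on $\Gamma_m$ and arithmetic on polynomials of degree at most $c$, including determinants of order at most $k$. Computing the moments takes $(d+1)^c$ operations per observation. This gives the stated time.
\end{proof}

\end{document}
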